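\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathrm{E}}
\def\P{\mathrm{P}}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\1{\mathbf{1}}
\def\ep{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\noi{\noindent}
\def\limfdd{\stackrel{\rm fdd}{\longrightarrow}}

\begin{document}

\title{Decay of correlations and scaling limits for nonlinear functions\\ of non-reversible particle systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\bf Abstract.} We study space-time random fields given by local functions of a stationary particle system on $\Z^d$, assuming neither reversibility nor monotonicity. For lattice gases with Bernoulli invariant measures we prove that correlations decay at least as fast as for symmetric exclusion, with an exponent determined by the Appell rank, and we find their exact asymptotics for $d\ge3$. We show that the Kipnis--Varadhan central limit theorem holds for translation invariant particle systems without any sector condition. For lattice gases with nonzero characteristic velocity we obtain a central limit theorem for every local function, a scaling transition for rank one when $d=1$, and its absence for higher ranks when $d\ge3$.
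\end{quote}

{\small \noi {\it Keywords:} scaling transition; long-range dependence; Appell rank; driven lattice gas; Kipnis--Varadhan theorem; mutual information; Nash inequality}

\section{Introduction}

Following \cite{ps2016}, a stationary random field (RF) has a {\it scaling transition} at $\gamma_0$ if its normalized sums over boxes with sides of order $\lambda$ and $\lambda^\gamma$ have one limit for all $\gamma<\gamma_0$ and an essentially different one for all $\gamma>\gamma_0$. Pilipauskait\.e and Surgailis \cite{ps2017} studied Appell polynomials $A_k(Y)$ of a moving average $Y$ with long-range dependence (LRD). They found that the rank $k$ governs the whole picture. The covariance decays as the $k$th power of that of $Y$, small ranks give a scaling transition, and large ranks give Brownian limits. They also suggested that the transition is typical of spatial LRD in general. Their proofs use an explicit expansion of the field in independent variables.

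We ask what remains true when LRD is produced by local interaction and no such expansion is available. The basic examples are the space-time fields
\begin{equation}\label{X}
X(u,t)=f(\tau_u\eta_t),\qquad u\in\Z^d,\ t\ge0,
\end{equation}
where $\eta_t$ is a stationary particle system which conserves the number of particles, $\tau_u$ is the shift, and $f$ is a centered local function. We consider the covariance $r_X(u,t):=\E X(0,0)X(u,t)$ and the sums
\begin{equation}\label{sums}
\Gamma_f(T):=\int_0^T f(\eta_t)\,\d t,\qquad
S^f_{\lambda,\gamma}(x,y):=\sum_{u:\,1\le u_i\le\lambda x_i}\Gamma_{\tau_uf}(\lambda^\gamma y),\quad (x,y)\in\R_+^d\times\R_+ .
\end{equation}
The {\it rank} $k$ of $f$ is the order of the first nonzero derivative of its mean with respect to the particle density.

For reversible systems much is known. Relaxation at the rate $t^{-d/2}$, in some cases up to $t^\ep$, was proved in \cite{bz1999}, \cite{jlqy1999}, \cite{ccr2005}; see also \cite{gyz2026} and its references. Kipnis and Varadhan \cite{kv1986} proved the central limit theorem (CLT) for $\Gamma_f$ whenever $f$ has a finite $H_{-1}$ norm.

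For non-reversible systems, the known extensions of \cite{kv1986} require a sector condition in its strong \cite{var1995}, graded \cite{svy2000} or relaxed \cite{htv2012} form, or a special structure such as that of a random walk with divergence-free drift \cite{kt2017}. For asymmetric simple exclusion, the CLT is known for $d\ge3$ \cite{svy2000}, and by monotonicity for $d\le2$ and density different from $1/2$ \cite{set2000}, \cite{ss2003}, \cite{ber2004}. For the same model with $d\ge3$ the density fluctuation field converges weakly \cite{ly1997}, \cite{clo2001}. Pointwise estimates of the covariance are listed as unproved in (\cite{bgs2016}, Sec.~1.4), even for $d\ge3$. For general driven lattice gases the closest work known to us is \cite{qv2013}, which bounds the Laplace transform of the diffusivity.

Our results are as follows. A {\it lattice gas} is a nondegenerate exclusion dynamics with arbitrary local rates which preserves a Bernoulli measure, and $v$ is its characteristic velocity (see Sec.~2).

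\begin{itemize}
\item[(R1)] Every lattice gas satisfies $\sup_u|r_X(u,t)|\le Ct^{-d/2}$. For rank $k\ge2$ the exponent improves to $\min(kd/2,1+d/2)-\ep$. These exponents are optimal in this class of models.
\item[(R2)] For $d\ge3$ and $k=1$, the covariance is pointwise asymptotic to a multiple of a heat kernel centered at $vt$.
\item[(R3)] For translation invariant particle systems with finitely many states per site and local forward and backward rates, the Kipnis--Varadhan theorem holds with no sector condition.
\item[(R4)] For every lattice gas, $\Gamma_f$ satisfies the CLT if $kd>2$ or $v\ne0$.
\item[(R5)] Let $v\ne0$. If $d=k=1$, then $X$ has a scaling transition at $\gamma_0=1$. If $d\ge3$ and $k\ge2$, the limit is the same multiple of Brownian sheet for all $\gamma$.
\end{itemize}

The main tool is the information per site which $\eta_t$ carries about $\eta_0$. This quantity is bounded and monotone in $t$. It does not depend on where the information has been transported, and so it is insensitive to the drift. Its monotonicity alone gives (R3), and an inequality of Nash type for it gives (R1). We were guided by Nash's argument \cite{nash1958} and by the entropy method for harmonic functions of a single random walk \cite{kai1983}, \cite{bdky2015}. We also use Peligrad's idea \cite{pel2020} of conditioning on both endpoints of the path.

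Sec.~2 contains the assumptions and the facts that we quote. The theorems are stated in Sec.~3 and illustrated in Sec.~4. Sec.~5 presents the two entropy estimates, and Sec.~6 some variance bounds for space-time sums. The theorems are proved in Sec.~7 and the propositions in Sec.~8.

\smallskip

{\it Notation.} $\|\cdot\|_p$ is the $L^p$ norm, $\|\cdot\|:=\|\cdot\|_2$, and $\la\cdot,\cdot\ra$ is the corresponding scalar product. Positive constants $C,c$ may change from line to line. We put $\Lambda_n:=\{1,\dots,n\}^d$, $(\tau_u\eta)(w):=\eta(u+w)$ and $\tau_uf:=f\circ\tau_u$. A function is local if it depends on finitely many sites. The configuration $\eta^{u,w}$ is $\eta$ with the values at $u,w$ exchanged, and $\nabla_{u,w}g(\eta):=g(\eta^{u,w})-g(\eta)$. The letter $b$ denotes a nearest-neighbor bond. $H$ and $I$ are Shannon entropy and mutual information, and $\limfdd$ is convergence of finite-dimensional distributions.

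\section{Assumptions and preliminaries}

\noi{\bf Assumption (A1)} \ $\eta_t$ is a stationary Markov process on $\mathbb{S}^{\Z^d}$, with $\mathbb{S}$ finite, whose marginal law $\nu$ is shift invariant. Its generator is
$$
Lg(\eta)=\sum_{u\in\Z^d}\sum_{\sigma\in\mathbb{S}^B}c(\tau_u\eta,\sigma)\big(g(\eta^{u;\sigma})-g(\eta)\big),
$$
where $B$ is finite, $c\ge0$ is local, and $\eta^{u;\sigma}$ is $\eta$ with its values on $u+B$ replaced by $\sigma$. The time-reversed process has a generator $L^*$ of the same form.

\medskip

Write $P_t,P_t^*$ for the two semigroups and $L^s:=(L+L^*)/2$. Local functions are a core for $L$ and for $L^*$ \cite{lig1985}. Put
$$
\mathcal{E}(g):=-\la g,Lg\ra,\qquad \|f\|_{-1}:=\sup\{\la f,g\ra:\ g\text{ local},\ \mathcal{E}(g)\le1\}.
$$
By (\cite{klo2012}, Lemma 2.4), for $f\in L^2(\nu)$,
\begin{equation}\label{KV}
\big\|\sup_{t\le T}|\Gamma_f(t)|\,\big\|\le CT^{1/2}\|f\|_{-1}.
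\end{equation}
For local $g$, the martingale $M^g_t:=g(\eta_t)-g(\eta_0)-\Gamma_{Lg}(t)$ has variance $2t\mathcal{E}(g)$. Let $\widehat M^g$ be the same martingale for the reversed process $\eta_{T-t}$. Then
\begin{equation}\label{fb}
\Gamma_{-L^sg}(T)=(M^g_T+\widehat M^g_T)/2 .
\end{equation}
By the Riesz representation theorem, any $f$ with $\|f\|_{-1}<\infty$ is a limit in $\|\cdot\|_{-1}$ of functions $-L^sg$ with $g$ local.

\medskip

\noi{\bf Assumption (A2)} \ $\eta_t$ is a {\it lattice gas}. That is, $\mathbb{S}=\{0,1\}$, the process is stationary under the Bernoulli measure $\nu=\nu_\rho$ with $0<\rho<1$, and
$$
Lg=\sum_{u\in\Z^d}\sum_z(\tau_uc_z)\nabla_{u,u+z}g .
$$
Here $z$ runs over a finite set, and $c_z\ge0$ is local and vanishes outside $\{\eta(0)=1,\eta(z)=0\}$. The vectors $z$ for which $c_z>0$ on all of this event generate the group $\Z^d$.

\medskip

Let $\chi:=\rho(1-\rho)$ and $\xi(u):=\chi^{-1/2}(\eta(u)-\rho)$. We write $\xi:=\xi(0)$, and $\xi_t(u)$ for the value of $\xi(u)$ at time $t$. The products $\xi^A:=\prod_{u\in A}\xi(u)$ form an orthonormal basis of $L^2(\nu)$, and $|A|$ is called the degree of $\xi^A$.

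We have $\nu(Lg)=\sum_u\la g,\tau_uq\ra$, where $q:=\sum_z\nabla_{0,z}c_z$ has mean zero. Thus invariance of $\nu$ means that the coefficients $\la q,\xi^A\ra$ sum to zero over the translates of each $A$. Equivalently, $\sum_u\tau_uq=0$ on all large tori. Consequently all Bernoulli measures are invariant, on large tori and on $\Z^d$, and the reversed process is again a lattice gas. In particular, (A2) implies (A1).

A nearest-neighbor transposition is a product of boundedly many transpositions along the generating vectors. Therefore, on $\Z^d$ and uniformly on large tori,
\begin{equation}\label{comp}
\mathcal{E}(g)\ge c\sum_b\|\nabla_bg\|^2=2c\la g,-\Delta g\ra,\qquad \Delta:=\sum_b\nabla_b .
\end{equation}
Routing each jump along a fixed lattice path gives centered local functions $j_1,\dots,j_d$, the currents, such that
\begin{equation}\label{cons}
L\xi=\sum_{i=1}^d(\tau_{-e_i}j_i-j_i).
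\end{equation}

For local $f$ put $a_m(f):=\sum_{|A|=m}\la f,\xi^A\ra$, so that $\nu_{\rho+s\sqrt\chi}(f)=\sum_ma_m(f)s^m$. The {\it characteristic velocity} is
$$
v:=(a_1(j_1),\dots,a_1(j_d))=\frac{\d}{\d\rho}\sum_zz\,\nu_\rho(c_z).
$$

\noi{\bf Assumption (A3)$_k$} \ $f$ is local, $\nu(f)=0$, and $f$ has rank $k:=\inf\{m:a_m(f)\ne0\}\le\infty$.

\medskip

Note that $\hat j_i:=j_i-v_i\xi$ has rank at least 2. If $f$ depends only on $\Lambda_n$, let $f_n$ be its average over all permutations of $\Lambda_n$. Then $f_n=\sum_ma_m(f)\binom{n^d}{m}^{-1}\sum_{A\subset\Lambda_n,|A|=m}\xi^A$. Hence (A3)$_k$ gives
\begin{equation}\label{fn}
\|f_n\|\le Cn^{-kd/2}.
\end{equation}

We use four known facts.

\begin{itemize}
\item[(F1)] For the uniform law on configurations in $\Lambda_n$ with any fixed number of particles,
$\E[g^2\log(g^2/\E g^2)]\le Cn^2\sum_{b\subset\Lambda_n}\E(\nabla_bg)^2$ with $C=C(d)$ \cite{yau1997}, \cite{cmr2002}. The same bound then holds for ${\rm Var}(g)$.
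\item[(F2)] A local $g$ of degree at most $m$ satisfies $\|g\|_p\le C(m,p,\rho)\|g\|$ for $p<\infty$ (\cite{od2014}, Ch.~10).
\item[(F3)] $\e^{t\Delta}$ preserves the degree. If $|A|=|B|$, then $0\le\la\xi^B,\e^{t\Delta}\xi^A\ra\le\prod_{u\in A}\P(u+R_t\in B)$, where $R_t$ is a continuous-time simple random walk (\cite{lig1985}, Proposition VIII.1.7). Hence
\begin{equation}\label{heat}
\sum_u\la\xi^{B+u},\e^{t\Delta}\xi^A\ra\le C(1+t)^{-(|A|-1)d/2}.
\end{equation}
\item[(F4)] Let $S_n$ be the partial sums of a stationary ergodic sequence in $L^2$, adapted to a stationary filtration. If $\sum_nn^{-3/2}\|\E(S_n|\mathcal{F}_0)\|<\infty$, then $\|S_n-M_n\|=o(n^{1/2})$ for a square integrable martingale $M_n$ with stationary ergodic increments \cite{mw2000}, \cite{pu2005}.
\end{itemize}

\section{Main results}

Put $p_k:=\min(kd/2,\,1+d/2)$.

\begin{theorem}\label{t1}
Let (A2) and (A3)$_k$ hold. For every $\ep>0$ there is $C<\infty$ such that
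$$
\|P_tf\|^2+\sup_{u\in\Z^d}|r_X(u,t)|\le Ct^{-p_k+\ep},\qquad t\ge1 .
$$
If $k=1$ or $k=\infty$, this holds with $\ep=0$.
\end{theorem}

\begin{theorem}\label{t2}
Let (A2) hold and $d\ge3$. There is a nondegenerate centered Gaussian density $\varphi$ on $\R^d$ such that, for all local $f,g$ and all $K<\infty$,
$$
\lim_{t\to\infty}\ \sup_{|u-vt|\le K\sqrt t}\Big|t^{d/2}{\rm Cov}\big(f(\eta_0),g(\tau_u\eta_t)\big)-a_1(f)a_1(g)\varphi\Big(\frac{u-vt}{\sqrt t}\Big)\Big|=0 .
$$
\end{theorem}

The next result needs no conservation law, product structure or mixing rate. Below, $W$ is a standard two-sided Brownian motion.

\begin{theorem}\label{t3}
Let (A1) hold and let the process be ergodic in time. If $f\in L^2(\nu)$ and $\|f\|_{-1}<\infty$, then $\sigma_f^2:=\lim_{T\to\infty}T^{-1}\E\Gamma_f(T)^2$ exists and is finite. Moreover, $T^{-1/2}\Gamma_f(T\cdot)$ converges in law to $\sigma_fW$ in $C[0,1]$.
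\end{theorem}

For lattice gases the CLT extends beyond $H_{-1}$.

\begin{theorem}\label{t4}
Let (A2) and (A3)$_k$ hold, and let $kd>2$ or $v\ne0$. Then $T^{-1/2}\Gamma_f(Ty)\limfdd\sigma_fW(y)$ for some $\sigma_f\in[0,\infty)$.
\end{theorem}

Finally we describe the anisotropic limits as $\lambda\to\infty$.

\begin{theorem}\label{t5}
Let (A2) and (A3)$_k$ hold, and let $v\ne0$.

\noi (i) If $d=k=1$, then $\lambda^{-\beta(\gamma)}S^f_{\lambda,\gamma}(x,y)\limfdd a_1(f)V_\gamma(x,y)$, where $\beta(\gamma):=\max(1/2+\gamma,\,1+\gamma/2)$ and
$$
V_\gamma(x,y):=\begin{cases}yW(x),&\gamma<1,\\ \int_0^y(W(x-vt)-W(-vt))\,\d t,&\gamma=1,\\ |v|^{-1/2}xW(y),&\gamma>1.\end{cases}
$$
In particular, $X$ has a scaling transition at $\gamma_0=1$.

\noi (ii) If $d\ge3$ and $k\ge2$, there is $\sigma\ge0$ such that $\lambda^{-(d+\gamma)/2}S^f_{\lambda,\gamma}\limfdd\sigma B$ for every $\gamma>0$, where $B$ is Brownian sheet on $\R_+^{d+1}$.
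\end{theorem}

\noi{\sc Remark 3.1} \ The unbalanced limits in (i) are multiples of the fractional Brownian sheets $B_{1/2,1}$ and $B_{1,1/2}$. They are `slides' in the terminology of \cite{ps2017}.

\medskip

\noi{\sc Remark 3.2} \ Theorem \ref{t5} does not cover all pairs $(d,k)$, nor the case $v=0$. Also, for $d\le2$ a nonlinear flux can make the system superdiffusive \cite{bs2010}, \cite{qv2013}, \cite{mou2026}. Theorem \ref{t1} holds for these systems, but is not expected to be sharp for them.

\section{Examples: driven lattice gases}

\paragraph{Example 1. Simple exclusion.} Let $c_z=p(z)\eta(0)(1-\eta(z))$, where the support of $p$ is finite and generates $\Z^d$. Then $v=(1-2\rho)\sum_zzp(z)$. For $f=\xi$ we have $r_X(u,t)=\P(Q_t=u)$, where $Q_t$ is a second-class particle started at the origin. Theorem \ref{t1} gives $\sup_u\P(Q_t=u)\le Ct^{-d/2}$, and Theorem \ref{t2} is a local limit theorem for $Q_t$ when $d\ge3$. Theorem \ref{t4} includes $\rho=1/2$ with $d=2,k\ge2$ or $d=1,k\ge3$. As far as we know, neither sector conditions nor monotonicity reach these cases when $p$ has a drift.

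If $L=\Delta$, then $\|P_t\xi^A\|^2$ is a return probability of $|A|$ particles and has order $t^{-|A|d/2}$. Also $\|P_t(\xi(e_1)-\xi)\|^2$ has order $t^{-1-d/2}$. So $p_k$ cannot be increased, and Theorem \ref{t4} can fail when $v=0$ and $kd\le2$.

\paragraph{Example 2. Rates depending on the neighbors.} For $\delta>-1/2$ let
$$
c_{e_i}=\eta(0)(1-\eta(e_i))\big(1+\delta\eta(-e_i)+\delta\eta(2e_i)\big),\qquad 1\le i\le d .
$$
The translates of $\nabla_{0,e_i}c_{e_i}=(\eta(e_i)-\eta(0))(1+\delta\eta(-e_i)+\delta\eta(2e_i))$ sum to zero on a torus, so (A2) holds. The mean flux in each direction is $\rho(1-\rho)(1+2\delta\rho)$. Thus $v\ne0$ for all densities except one.

\section{Two entropy estimates}

\begin{proposition}\label{p1}
Let (A2) hold.

\noi (i) Consider the stationary process on a torus whose side $N$ is a large power of 2. Then $N^{-d}I(\eta_0;\eta_t)\le Ct^{-d/2}$ for $1\le t\le N$, with $C$ independent of $N$.

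\noi (ii) On $\Z^d$, let $h$ depend only on $\Lambda_n$, have degree at most $m$, and satisfy $h_n=0$. For every $\ep>0$,
\begin{equation}\label{smooth}
\|P_th\|\le C_{m,\ep}\,n^{1+d/2}\|h\|\,t^{-1/2-d/4+\ep},\qquad t\ge1 .
\end{equation}
Moreover, $\|P_th\|\le C_ht^{-1/2-d/4}$ with a constant depending on $h$.
\end{proposition}

The second estimate says that the endpoints of a long path say almost nothing about a local martingale functional of it.

\begin{proposition}\label{p2}
Let (A1) hold. For every local $g$, $\|\E(M^g_T|\eta_0,\eta_T)\|=o(T^{1/2})$ as $T\to\infty$.
\end{proposition}

\section{Variance of space-time sums}

We first record, in the form that we need, a standard Boltzmann--Gibbs estimate and its consequence for transport; cf.\ \cite{clo2001}, \cite{gon2008}.

\begin{proposition}\label{p3}
Let (A2) hold, $s\ge1$ and $0\le t\le s$.

\noi (i) If $g$ is local and $a_0(g)=a_1(g)=0$, and $\kappa_r(u)$ are weights continuous in $r$ with a common finite support, then
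$$
\Big\|\int_0^t\sum_u\kappa_r(u)g(\tau_u\eta_r)\,\d r\Big\|\le C_gs^{3/4}\sup_r\|\kappa_r\|_{\ell^2}.
$$

\noi (ii) If $G\in C_c^\infty(\R^d)$ and $s\le m^2$, then
$$
\Big\|\sum_uG\Big(\frac um\Big)\xi_t(u)-\sum_uG\Big(\frac{u+vt}m\Big)\xi_0(u)\Big\|\le C_Gm^{d/2-1}s^{3/4}.
$$
\end{proposition}

For centered functionals $U,U'$ of the path and $\theta\in\R^d$, put
$$
\la U,U'\ra_\theta:=\sum_u\e^{-\i\theta\cdot u}\E[(\tau_uU)\overline{U'}],\qquad
[U]_\theta^2:=\la U,U\ra_\theta=\lim_{n\to\infty}n^{-d}\Big\|\sum_{u\in\Lambda_n}\e^{-\i\theta\cdot u}\tau_uU\Big\|^2 .
$$
For all functionals used below, the series converges absolutely by the finite speed of propagation. In this seminorm $\tau_wU=\e^{\i\theta\cdot w}U$, and $P_t$ is a contraction. Define
$$
N_\theta(f):=\sup_{T>0,\ \omega\in\R}T^{-1/2}\Big[\int_0^T\e^{\i\omega t}f(\eta_t)\,\d t\Big]_\theta .
$$
Let $\mathcal{C}_2$ be the linear span of the $\xi^A$ with $|A|\ge2$.

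\begin{proposition}\label{p4}
Let (A2) hold, $d\ge3$, and let $f$ be local with $a_0(f)=a_1(f)=0$. Then $\sup_\theta N_\theta(f)<\infty$. For every $\ep>0$ one can write
$$
f=Lg+h+l,\qquad g,h\in\mathcal{C}_2,\qquad \limsup_{\theta\to0}N_\theta(h)\le\ep,
$$
where $l$ is a linear combination of the $\xi(u)$ with $a_1(l)=0$.
\end{proposition}

For simple exclusion this is the fluctuation-dissipation decomposition of Landim and Yau \cite{ly1997}. Our proof for general rates uses the grading by degree, as in \cite{ly1997}, \cite{svy2000}, \cite{htv2012}.

\section{Proofs of Theorems \ref{t1}--\ref{t5}}

\noi{\it Proof of Theorem \ref{t1}.} The reversed process satisfies (A2), and
\begin{equation}\label{split}
\la f,P_t\tau_ug\ra=\la P^*_{t/2}f,\tau_uP_{t/2}g\ra .
\end{equation}
So it suffices to bound $\|P_tf\|$. We may assume that $f$ depends only on $\Lambda_{n_0}$. The case $k=\infty$ is the last claim of Proposition \ref{p1}.

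Let $k<\infty$ and $n=2^{i_0}n_0$. Apply \eqref{smooth} and \eqref{fn} to $f-f_{n_0}$ and to the differences $f_{2^in_0}-f_{2^{i+1}n_0}$. This gives
\begin{equation}\label{tele}
\|P_t(f-f_n)\|\le Ct^{-1/2-d/4+\ep}\sum_{i=0}^{i_0}2^{i(1+d/2-kd/2)}.
\end{equation}
Take $n$ of order $t^{1/2}$ and add $\|P_tf_n\|\le Cn^{-kd/2}$. Since $\ep$ is arbitrary, this proves the first assertion.

Let $k=1$. The function $f-a_1(f)\xi$ has rank at least 2, and $p_2>p_1$. So we may take $f=\xi$. The case $k=\infty$, applied to $\xi(e_i)-\xi$, gives $\|P_t(\xi(u)-\xi)\|\le C|u|t^{-1/2-d/4}$. Averaging over $u\in\Lambda_n$ we get $\|P_t\xi\|\le Cnt^{-1/2-d/4}+n^{-d/2}$. The choice $n=\lceil t^{1/2}\rceil$ completes the proof. \hfill$\Box$

\medskip

\noi{\it Proof of Theorem \ref{t2}.} By \eqref{split} and Theorem \ref{t1} we may take $f=g=\xi$. In the seminorm $[\cdot]_\theta$, relation \eqref{cons} reads
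\begin{equation}\label{fib}
L\xi=\sum_i(\e^{-\i\theta_i}-1)(v_i\xi+\hat j_i).
\end{equation}
Write $\hat j_i=Lg_i+h_i+l_i$ as in Proposition \ref{p4}. Here $l_i=(\i\theta\cdot w_i+O(|\theta|^2))\xi$ for some $w_i\in\R^d$. Hence there is a real quadratic form $q_\ep$ such that
$$
L\xi=\big(-\i\theta\cdot v-q_\ep(\theta)+O(|\theta|^3)\big)\xi+\sum_i(\e^{-\i\theta_i}-1)(Lg_i+h_i).
$$

Fix $\theta$, and put $z_m(s):=\e^{\i ms\theta\cdot v}\la P_{m^2s}\xi,\xi\ra_{\theta/m}$ for $0\le s\le1$ and real $m\ge1$. Then $|z_m|\le1$ and $z_m(0)=1$. Differentiating and integrating back, we get
$$
z_m(s)=1-q_\ep(\theta)\int_0^sz_m+O(m^{-1})+\sum_i(\e^{-\i\theta_i/m}-1)\,\Phi(Lg_i+h_i),
$$
where $\Phi(h):=\int_0^{m^2s}\e^{\i t\theta\cdot v/m}\la P_th,\xi\ra_{\theta/m}\,\d t$. By Cauchy--Schwarz, $|\Phi(h)|\le mN_{\theta/m}(h)$. Integration by parts gives $|\Phi(Lg_i)|\le C+Cm^{-1}|\Phi(g_i)|=O(1)$. Therefore
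\begin{equation}\label{ode}
\limsup_{m\to\infty}\ \sup_{s\le1}\Big|z_m(s)-1+q_\ep(\theta)\int_0^sz_m\Big|\le d|\theta|\ep .
\end{equation}

Every sequence $m\to\infty$ has a subsequence along which $\int_0^sz_m$ converges uniformly to some $Z(s)$. We cannot have $Z\equiv0$, since \eqref{ode} would then give $z_m\to1$ and $Z(s)=s$. Comparing \eqref{ode} for two values of $\ep$ now shows that $q_\ep(\theta)$ has a limit $q(\theta)$ as $\ep\to0$. It follows that $z_m\to1-q(\theta)Z$ uniformly, and this limit must be $\e^{-sq(\theta)}$. The function $q$ does not depend on the subsequence. It is a quadratic form, and $q\ge0$ because $|z_m|\le1$.

The signed measure $\sum_ur_X(u,t)\delta_{(u-vt)/\sqrt t}$ has Fourier transform $z_{\sqrt t}(1)$. So it converges, as a tempered distribution, to the Gaussian law with Fourier transform $\e^{-q}$. On the other hand, \eqref{split} and Theorem \ref{t1} give
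$$
|r_X(u,t)|\le Ct^{-d/2},\qquad |r_X(u+e_i,t)-r_X(u,t)|\le Ct^{-(d+1)/2}.
$$
Thus $t^{d/2}r_X(u,t)$ is uniformly bounded and uniformly Lipschitz as a function of $(u-vt)/\sqrt t$. By the Arzel\`a--Ascoli theorem it converges locally uniformly to a density of that Gaussian law, which is therefore nondegenerate. Theorem \ref{t2} is proved. \hfill$\Box$

\medskip

\noi{\it Proof of Theorem \ref{t3}.} By \eqref{KV}, the set of $f$ for which the conclusions hold is closed in $\|\cdot\|_{-1}$. So we may take $f=-L^sg$ with $g$ local. Apply Proposition \ref{p2} to the process and to its reversal. By \eqref{fb},
\begin{equation}\label{ends}
\|\E(\Gamma_f(T)|\eta_0,\eta_T)\|=o(T^{1/2}).
\end{equation}

The next step follows \cite{pel2020}. Put $V(T):=\E\,{\rm Var}(\Gamma_f(T)|\eta_0,\eta_T)\le CT$. Given $\eta_0,\eta_s,\eta_{s+t}$, the paths on $[0,s]$ and $[s,s+t]$ are independent, and the law of each depends only on its own endpoints. Further conditioning reduces the mean conditional variance, so $V(s+t)\ge V(s)+V(t)$. Hence $V(T)/T$ has a finite limit $\sigma_f^2$. By \eqref{ends}, $T^{-1}\E\Gamma_f(T)^2\to\sigma_f^2$.

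The time-$m$ map of an ergodic flow is ergodic for all but countably many $m>0$. For such $m$ put
$$
Y_i:=\Gamma_f(im)-\Gamma_f((i-1)m),\qquad \zeta_i:=Y_i-\E(Y_i|\eta_{(i-1)m},\eta_{im}).
$$
The $\zeta_i$ are stationary ergodic martingale differences with variance $V(m)$. The remainder $\Gamma_f(nm)-\sum_{i\le n}\zeta_i$ equals $\E(\Gamma_f(nm)|\eta_0,\eta_m,\dots,\eta_{nm})$, so it is orthogonal to $\sum_{i\le n}\zeta_i$. Thus
$$
\lim_{n\to\infty}\frac1{nm}\Big\|\Gamma_f(nm)-\sum_{i\le n}\zeta_i\Big\|^2=\sigma_f^2-\frac{V(m)}m .
$$
The right-hand side tends to 0 as $m\to\infty$, and the martingale CLT gives convergence of finite-dimensional distributions.

Finally, $\E\Gamma_f(t)^4\le Ct^2$. For $t\le1$ this holds because $f$ is bounded, and for $t\ge1$ it follows from \eqref{fb} and \eqref{M4} below. This gives tightness and proves Theorem \ref{t3}. \hfill$\Box$

\medskip

\noi{\it Proof of Theorem \ref{t4}.} By Theorem \ref{t1} the process is mixing. We first show that if $kd>2$, or if $kd=2$ and $v\ne0$, then for some $\delta>0$
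\begin{equation}\label{MW}
\|U_Tf\|\le CT^{1/2-\delta},\qquad U_Tf:=\int_0^TP_tf\,\d t,\quad T\ge1 .
\end{equation}
By (F4) this proves the theorem in these cases. For $kd>2$ we have $p_k>1$, and \eqref{MW} follows from Theorem \ref{t1}.

\smallskip

\noi{\it Case $kd=2$, $v\ne0$.} Let $t$ be large, and let $m=2^{i_0}n_0$ be of order $t^{0.49}$. Take $G\in C_c^\infty((0,1)^d)$ with integral 1, and put
$$
Y:=m^{-d}\sum_uG(u/m)\xi(u),\qquad Q:=a_k(f)\big(Y^k-\nu(Y^k)\big).
$$
Then $\|Q\|\le C/m$ and $a_k(Q)=a_k(f)+O(1/m)$. When $k=2$, also $a_1(Q)=O(1/m)$. The formula preceding \eqref{fn} gives $\|Q_m-f_m\|\le Cm^{-3/2}$. Using \eqref{tele} for $f-f_m$ and \eqref{smooth} for $Q-Q_m$, with small $\ep$, we get
\begin{equation}\label{fQ}
\|P_t(f-Q)\|\le Cm^{d/2}t^{-1/2-d/4+\ep}+Cm^{-3/2}\le Ct^{-0.504}.
\end{equation}

Choose $s$ of order $m^{8/7}$ such that $t/s$ is an integer. For $r\le s$ let $Y'_r:=m^{-d}\sum_uG((u+vr)/m)\xi_0(u)$. Proposition \ref{p3}(ii) gives $\|Y(\eta_r)-Y'_r\|\le Cm^{-d/2-1/7}$. Both variables have $L^8$ norm $O(m^{-d/2})$, so by interpolation $\|Y(\eta_r)-Y_r'\|_4\le Cm^{-d/2-1/21}$. Hence $\|Y(\eta_r)^k-(Y_r')^k\|\le Cm^{-22/21}$.

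Since $v\ne0$, the variables $Y'_r$ and $Y'_{r'}$ are independent when $|r-r'|\ge Cm$. Therefore
$$
s^{-1}\|U_sQ\|\le s^{-1}\|\Gamma_Q(s)\|\le Cm^{-22/21}+Cm^{-1}(m/s)^{1/2}\le Ct^{-0.51}.
$$
Together with \eqref{fQ} and the contraction property of the semigroup, this gives
$$
\Big\|\int_t^{2t}P_rf\,\d r\Big\|\le t\|P_t(f-Q)\|+(t/s)\|U_sQ\|\le Ct^{0.496}.
$$
Summing over $t=T/2,T/4,\dots$ proves \eqref{MW}.

\smallskip

\noi{\it Case $k=d=1$, $v\ne0$.} Let $G$ be bounded, piecewise continuous and compactly supported. Approximating it in $L^2(\R)$ by smooth functions, we obtain from Proposition \ref{p3}(ii) that for every $K<\infty$
\begin{equation}\label{euler}
\sup_{t\le Km}\Big\|\sum_uG\Big(\frac um\Big)\xi_t(u)-\sum_uG\Big(\frac{u+vt}m\Big)\xi_0(u)\Big\|=o(m^{1/2}).
\end{equation}
Let $J^u_T$ be the net number of particles crossing the bond $(u,u+1)$ by time $T$, centered and divided by $\chi^{1/2}$. With $j:=j_1$,
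\begin{equation}\label{J}
J^u_T=\Gamma_{\tau_uj}(T)+\mathcal{M}^u_T,\qquad J^{u-1}_T-J^u_T=\xi_T(u)-\xi_0(u).
\end{equation}
Here the $\mathcal{M}^u$ are martingales with stationary increments, which are orthogonal for sites beyond a fixed distance. So $\|\sum_u\kappa(u)J_T^u\|\le CT\|\kappa\|_{\ell^2}$ for $T\ge1$.

We now use the classical ramp function $G_K(x):=(1-x/K)_+\1(x>0)$, as in \cite{gon2008}. Summation by parts gives
$$
\sum_uG_K(u/T)(\xi_T(u)-\xi_0(u))=G_K(1/T)J_T^0-\sum_{u\ge1}\kappa(u)J^u_T,\qquad\|\kappa\|_{\ell^2}^2\le(KT)^{-1}.
$$
The last sum has norm at most $C(T/K)^{1/2}$. Apply \eqref{euler} to the left-hand side. As $K\to\infty$, the function $G_K(\cdot+v)-G_K$ tends in $L^2(\R)$ to $\1_{(-v,\infty)}-\1_{(0,\infty)}$. Letting $T\to\infty$ and then $K\to\infty$, we get
\begin{equation}\label{J0}
\Big\|J^0_T-\sum_u\big(\1(u>-vT)-\1(u>0)\big)\xi_0(u)\Big\|=o(T^{1/2}).
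\end{equation}

Write $f=aj+g$ with $a:=a_1(f)/v$, so that $g$ has rank at least 2. Then $\Gamma_f=aJ^0+(\Gamma_g-a\mathcal{M}^0)$. By \eqref{J0}, the first term is asymptotically a function of $\eta_0$ and has a Brownian limit. By \eqref{MW} and (F4), the second term is within $o(T^{1/2})$ of a martingale with stationary ergodic increments. By the ergodic theorem the conditions of the martingale CLT hold almost surely for it, so this CLT also holds conditionally on $\eta_0$. The limit of $T^{-1/2}\Gamma_f(T\cdot)$ is thus a sum of two independent Brownian motions. Theorem \ref{t4} is proved. \hfill$\Box$

\medskip

\noi{\it Proof of Theorem \ref{t5}.} Fix $(x,y)$ and write $T:=\lambda^\gamma y$. Error terms are understood in $L^2$, so they may be estimated at each point separately.

\smallskip

\noi (i) Let $\gamma\le1$. Proposition \ref{p3}(i), applied to $f-a_1(f)\xi$, and \eqref{euler} give
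$$
S^f_{\lambda,\gamma}(x,y)=a_1(f)\int_0^T\sum_u\1(0<u+vt\le\lambda x)\xi_0(u)\,\d t+o(\lambda^{1/2}T).
$$
The claim follows from Donsker's theorem for the i.i.d.\ sequence $\xi_0(u)$.

Let $\gamma>1$, and write $f=aj+g$ as above. By \eqref{J},
$$
S^j_{\lambda,\gamma}(x,y)=\lfloor\lambda x\rfloor J^0_T+O\big(\lambda^{3/2}+(\lambda T)^{1/2}\big).
$$
The error is $o(\lambda T^{1/2})$, and by \eqref{J0} the main term gives the stated limit. It remains to show that $S^g_{\lambda,\gamma}(x,y)=o(\lambda T^{1/2})$.

For any $h\in L^2(\nu)$, the Markov property gives $\|\Gamma_h(2t)\|^2\le2\|\Gamma_h(t)\|^2+2\|\Gamma_h(t)\|\,\|U_th\|$. Iterating this and using the binary expansion of $T$, as in \cite{pu2005}, we obtain
$$
T^{-1/2}\|\Gamma_h(T)\|\le C\Big(\|h\|+\sum_{i\ge0}2^{-i/2}\|U_{2^i}h\|\Big),\qquad T\ge1 .
$$
Let $h$ be the average of $\tau_ug$ over $1\le u\le\lambda x$. Then $\|h\|\to0$, and by \eqref{MW} we have $\|U_th\|\le\min(t\|h\|,Ct^{1/2-\delta})$. So the right-hand side tends to 0 by dominated convergence.

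\smallskip

\noi (ii) Write $f=Lg+h+l$ as in Proposition \ref{p4}. Fix $\theta$ with $\theta\cdot v\ne0$. We have $\Gamma_{L\xi}(T)=\xi_T(0)-\xi_0(0)-M^\xi_T$, and $[M^\xi_T]^2_{\theta/\lambda}\le CT\lambda^{-2}$ because the jumps have bounded length. Hence \eqref{fib} and $\sup_\theta N_\theta(\hat j_i)<\infty$ give
$$
[\Gamma_l(T)]_{\theta/\lambda}\le C\lambda^{-1}[\Gamma_\xi(T)]_{\theta/\lambda}\le C(1+T^{1/2}/\lambda)=o(T^{1/2}).
$$
Thus $\limsup_\lambda T^{-1}[\Gamma_{h+l}(T)]^2_{\theta/\lambda}\le\ep^2$ for almost every $\theta$. By Proposition \ref{p4} the same expression is bounded uniformly in $\theta$ and $\lambda$.

The variance of $S^{h+l}_{\lambda,\gamma}(x,y)$ is the integral of the spectral density $(2\pi)^{-d}[\Gamma_{h+l}(T)]_\theta^2$ against the squared modulus of the Fourier transform of the box. After the substitution $\theta\to\theta/\lambda$, this kernel is at most $C\lambda^{2d}\prod_i\min(1,\theta_i^{-2})$. Dominated convergence gives
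$$
\limsup_{\lambda\to\infty}\lambda^{-d-\gamma}\|S^{h+l}_{\lambda,\gamma}(x,y)\|^2\le C_{x,y}\ep^2 .
$$

Next, $S^{Lg}_{\lambda,\gamma}(x,y)=-\sum_uM_T^{\tau_ug}+O(\lambda^{d/2})$, where $u$ runs over the box. These martingales have bounded jumps. The predictable covariation of those for $x$ and $x'$ is the time integral of a sum of translates of one local function over the intersection of the boxes, plus a boundary term $O(\lambda^{d-1}T)$. Let $\sigma_\ep^2$ be the mean of that local function. By the spatial law of large numbers, the covariation divided by $\lambda^{d+\gamma}$ tends in $L^2$ to $\sigma_\ep^2y\prod_i\min(x_i,x_i')$. The martingale CLT yields the limit $\sigma_\ep B$, with $\sigma_\ep$ independent of $\gamma$. The previous display gives $|\sigma_\ep-\sigma_{\ep'}|\le C(\ep+\ep')$, and we conclude by letting $\ep\to0$. Theorem \ref{t5} is proved. \hfill$\Box$

\section{Proofs of Propositions \ref{p1}, \ref{p2}, \ref{p3} and \ref{p4}}

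\noi{\it Proof of Proposition \ref{p1}.} (i) Let $\phi=\phi_t$ be the density, with respect to $\nu$, of the conditional law of $\eta_t$ given $\eta_0$. It is a random function, and $\E\phi\equiv1$ by stationarity. Put
$$
\mathcal{I}(t):=N^{-d}I(\eta_0;\eta_t)=N^{-d}\E\,\nu(\phi\log\phi),\qquad
D_b:=\nu\big((\nabla_b\sqrt\phi)^2\big),\qquad \mathcal{D}(t):=N^{-d}\sum_b\E D_b .
$$
By translation invariance, $\E D_b\le\mathcal{D}(t)$ for each $b$. The inequality $a\log(a'/a)\le2\sqrt a(\sqrt{a'}-\sqrt a)$ and \eqref{comp} give
\begin{equation}\label{diss}
-\mathcal{I}'(t)\ge2N^{-d}\E\,\mathcal{E}(\sqrt\phi)\ge c\mathcal{D}(t).
\end{equation}
We claim that for every power of two $\ell\le N^{1/2}$,
\begin{equation}\label{nash}
\mathcal{I}(t)\le C\big(\ell^2\mathcal{D}(t)+\ell^{-d}\big).
\end{equation}

Divide the torus into $n=(N/\ell)^d$ cubes $B_1,\dots,B_n$ of side $\ell$, ordered so that consecutive cubes are adjacent. Let $K=(K_1,\dots,K_n)$ be their particle numbers. Given $K$, the measure $\nu$ is a product of uniform laws. The inequality (F1) tensorizes, so the chain rule for entropy gives
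\begin{equation}\label{fine}
I(\eta_0;\eta_t)-I(\eta_0;K(\eta_t))\le C\ell^2N^d\mathcal{D}(t).
\end{equation}

To bound $I(\eta_0;K(\eta_t))$, we show that the law $\pi$ of $K$ under $\phi\nu$ is spread out. Fix $i<n$, and let $\iota\in\Z^n$ be the change in $K$ when one particle moves from $B_i$ to $B_{i+1}$. Put
$$
\delta_i:=\sum_{K\in\Z^n}|\pi(K-\iota)-\pi(K)|=\sup_{|\psi|\le1}\nu\big(\phi\,[\psi(K+\iota)-\psi(K)]\big).
$$
Let $R:=\chi^{-1}\ell^{-2d}K_i(\ell^d-K_{i+1})$, and let $R'$ be the same expression with $i$ and $i+1$ exchanged. The changes of variable $\eta\to\eta^{u,w}$ give
$$
\nu\big(\phi R\,\psi(K+\iota)\big)=\chi^{-1}\ell^{-2d}\sum_{u\in B_i,\,w\in B_{i+1}}\nu\big(\phi(\eta^{u,w})\,\eta(w)(1-\eta(u))\,\psi(K)\big).
$$
If $\phi(\eta^{u,w})$ is replaced by $\phi(\eta)$, the right-hand side becomes $\nu(\phi R'\psi(K))$. Hence
$$
\delta_i\le\nu\big(\phi(|R-1|+|R'-1|)\big)+\chi^{-1}\ell^{-2d}\sum_{u\in B_i,\,w\in B_{i+1}}\nu|\nabla_{u,w}\phi| .
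$$
Since $\E\phi\equiv1$, the first term has mean $O(\ell^{-d/2})$. Each transposition $(u,w)$ is a product of $O(\ell)$ nearest-neighbor ones, all preserving $\nu$, and $\nu|\nabla_b\phi|\le2D_b^{1/2}$. Therefore
\begin{equation}\label{TV}
\E\delta_i\le C\big(\ell^{-d/2}+\ell\,\mathcal{D}(t)^{1/2}\big).
\end{equation}

Pass to the coordinates $Y_i:=K_1+\dots+K_i$, evaluated at $\eta_t$. Fixing all $Y_{i'}$ with $i'\ne i$ confines $K$ to a line in the direction $\iota$. The maximum of $\pi$ on such a line is at most its total variation along the line. So these maxima, summed over all the lines, give at most $\delta_i$. The entropy of a law is at least minus the logarithm of its largest atom. By Jensen's inequality,
$$
H(K(\eta_t)|\eta_0)\ge\sum_{i<n}H\big(Y_i\,|\,\eta_0,(Y_{i'})_{i'\ne i}\big)\ge-\sum_{i<n}\log\E\delta_i .
$$
Unconditionally the $K_i(\eta_t)$ are binomial, so $H(K(\eta_t))\le n(\log\ell^{d/2}+C)$. Subtracting and using \eqref{TV}, we obtain
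$$
I(\eta_0;K(\eta_t))\le\log\ell^{d/2}+Cn+n\log\big(1+(\ell^{d+2}\mathcal{D}(t))^{1/2}\big)\le Cn\big(1+\ell^{d+2}\mathcal{D}(t)\big),
$$
where we used $\ell^d\le n$. Together with \eqref{fine} this proves \eqref{nash}.

By \eqref{diss} and \eqref{nash}, $\mathcal{I}\le C_1(-\ell^2\mathcal{I}'+\ell^{-d})$ for some $C_1\ge1$. Thus
$$
\mathcal{I}(2t)\le\e^{-t/(C_1\ell^2)}\mathcal{I}(t)+C_1\ell^{-d}.
$$
For $dC_1\le t\le N$, take the largest power of two $\ell$ with $dC_1\ell^2\le t$. Then $\mathcal{I}(2t)\le\e^{-d}\mathcal{I}(t)+Ct^{-d/2}$. Since $\mathcal{I}\le\log2$ and $2^{d/2}\e^{-d}<1$, iteration proves (i).

\smallskip

\noi (ii) We may assume $t\ge2$, and we work first on the torus. By (i) and \eqref{diss} there is $s\in[t/2,t]$ with $\mathcal{D}(s)\le Ct^{-1-d/2}$. For local $F$ we have $P_s\nabla_bF(\eta_0)=\nu(F\nabla_b\phi_s)$. Put $F^b:=F+\nabla_bF$. By Cauchy--Schwarz,
$$
|P_s\nabla_bF|^2\le2D_b\,P_s\big(F^2+(F^b)^2\big).
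$$
Use H\"older's inequality, the bound $D_b\le2$, and the contraction property of the semigroup in $L^p$. For $1<p\le\infty$ this yields
\begin{equation}\label{grad}
\|P_t\nabla_bF\|\le\|P_s\nabla_bF\|\le C\|F\|_{2p}\,t^{-(1/2+d/4)(1-1/p)}.
\end{equation}
Letting $N\to\infty$ with $t$ fixed, we get the same bound for $\|P_t\nabla_bF\|$ on $\Z^d$.

Since $h_n=0$, there is a function $G$ of the sites in $\Lambda_n$ with $G_n=0$ and $\sum_{b\subset\Lambda_n}\nabla_bG=h$. This self-adjoint operator preserves the degree, so $G$ has degree at most $m$. Put $F_b:=-\nabla_bG/2$. Then $h=\sum_{b\subset\Lambda_n}\nabla_bF_b$, and by (F1)
$$
\sum_{b\subset\Lambda_n}\|F_b\|^2=-\la G,h\ra/2\le Cn^2\|h\|^2 .
$$
By (F2) and Cauchy--Schwarz, $\sum_b\|F_b\|_{2p}\le C_{m,p}n^{1+d/2}\|h\|$. Now \eqref{grad} with large $p$ gives \eqref{smooth}, and with $p=\infty$ it gives the last claim. Proposition \ref{p1} is proved. \hfill$\Box$

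\medskip

\noi{\it Proof of Proposition \ref{p2}.} Let $G=\sum_{u\in\Lambda}\kappa(u)\tau_ug$, where $\Lambda$ is finite and $|\kappa(u)|\le\delta\le1$. The jumps of $G(\eta_t)$ have size $O(\delta)$ and total rate $O(|\Lambda|)$, so $\e^{-G}L\e^G-LG\le C\delta^2|\Lambda|$. The exponential martingale then gives
\begin{equation}\label{expM}
\E\big(\exp M^G_s\,\big|\,\eta_0\big)\le\exp(C\delta^2s|\Lambda|).
\end{equation}
In particular, taking $G=\pm s^{-1/2}g$ we get
\begin{equation}\label{M4}
\|M^g_s\|_4\le Cs^{1/2},\qquad s\ge1 .
\end{equation}

Let $H_n(t)$ be the conditional entropy of $\eta_t$ restricted to $\Lambda_n$, given the entire configuration $\eta_0$. By subadditivity and shift invariance, the limit $\bar H(t):=\lim_nn^{-d}H_n(t)\le\log|\mathbb{S}|$ exists.

Fix $0<s<T$, and let $Y$ be the restriction of $\eta_T$ to $\Lambda_n$. Let $\pi_r$ be the conditional law of $Y$ given the path on $[0,r]$. By the Markov property and stationarity,
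\begin{equation}\label{gain}
0\le\E\log\frac{\pi_s(Y)}{\pi_0(Y)}=H_n(T)-H_n(T-s).
\end{equation}
Hence $\bar H$ is nondecreasing and has a finite limit at infinity.

Let $\psi$ be a local function of two configurations with $|\psi|\le1$. For $\sigma\in\mathbb{S}^{\Lambda_n}$ put
$$
F(\sigma):=\delta\sum_u\psi(\tau_u\eta_0,\tau_u\sigma)M_s^{\tau_ug},
$$
where the sum is over the $n^d(1+o(1))$ sites $u\in\Lambda_n$ for which the summand is defined. For fixed $\sigma$, the variable $F(\sigma)$ is determined by the path on $[0,s]$, and its coefficients are determined by $\eta_0$. Jensen's inequality and \eqref{expM} give
$$
\E F(Y)-\E\log\frac{\pi_s(Y)}{\pi_0(Y)}\le\log\E\Big[\e^{F(Y)}\frac{\pi_0(Y)}{\pi_s(Y)}\Big]\le\log\E\sum_\sigma\pi_0(\sigma)\e^{F(\sigma)}\le C\delta^2sn^d .
$$
By shift invariance, all terms of $F(Y)$ have the same mean. Divide by $n^d$, use \eqref{gain}, and let $n\to\infty$:
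$$
\delta\,\E[\psi(\eta_0,\eta_T)M^g_s]\le\bar H(T)-\bar H(T-s)+C\delta^2s .
$$
The constant $C$ does not depend on $\psi$. The supremum of the left-hand side over $\psi$ is $\delta\|\E(M_s^g|\eta_0,\eta_T)\|_1$.

Take $s=(1-\ep)T$ and $\delta=\ep T^{-1/2}$. We have $\bar H(T)-\bar H(\ep T)\to0$ and $\|M^g_T-M^g_s\|\le C(\ep T)^{1/2}$. Therefore
$$
\limsup_{T\to\infty}T^{-1/2}\|\E(M_T^g|\eta_0,\eta_T)\|_1\le C(\ep+\ep^{1/2}).
$$
Letting $\ep\to0$ gives the claim in $L^1$, and \eqref{M4} upgrades it to $L^2$. Proposition \ref{p2} is proved. \hfill$\Box$

\medskip

\noi{\it Proof of Proposition \ref{p3}.} Let $F_r$ be a linear combination of finitely many fixed functions in $L^2(\nu)$ with finite $\|\cdot\|_{-1}$ norm, with coefficients continuous in $r$. Then
\begin{equation}\label{KVt}
\Big\|\int_0^tF_r(\eta_r)\,\d r\Big\|^2\le2\int_0^t\|F_r\|_{-1}^2\,\d r\le C\int_0^t\la F_r,(-\Delta)^{-1}F_r\ra\,\d r .
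\end{equation}
Indeed, if $F_r=-L^sg_r$ with $g_r$ local and piecewise constant in $r$, the first inequality follows from \eqref{fb} and the orthogonality of martingale increments. The general case follows by approximation, using \eqref{KV}. The second inequality is a consequence of \eqref{comp}.

\smallskip

\noi (i) Put $F:=\sum_u\kappa(u)\tau_ug$. Then $\la F,\e^{r\Delta}F\ra\le C(1+r)^{-1/2}\|\kappa\|^2_{\ell^2}$. For the terms of degree at least 2 this follows from \eqref{heat}. For the linear terms, $a_1(g)=0$ gives a Fourier multiplier bounded by $C|\theta|^2\e^{-cr|\theta|^2}$.

Split $F=\e^{s\Delta}F+(1-\e^{s\Delta})F$. The first part has norm at most $Cs^{-1/4}\|\kappa\|_{\ell^2}$, and we integrate it using Minkowski's inequality. To the second part we apply \eqref{KVt} and the bound $(1-\e^{-s\mu})^2/\mu\le\int_0^s\e^{-r\mu}\,\d r$ for $\mu>0$. Each part contributes at most $Cs^{3/4}\sup_r\|\kappa_r\|_{\ell^2}$.

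\smallskip

\noi (ii) Put $\kappa_r(u):=G((u+v(t-r))/m)$. By \eqref{cons}, the drift of $\sum_u\kappa_r(u)\xi_r(u)$ is
$$
\sum_{u,i}(\kappa_r(u+e_i)-\kappa_r(u))\,\tau_u\hat j_i+\sum_u\Big(\frac{\d\kappa_r(u)}{\d r}+\sum_iv_i(\kappa_r(u+e_i)-\kappa_r(u))\Big)\xi(u).
$$
By (i), the first sum contributes $O(m^{d/2-1}s^{3/4})$. The second has $O(m^d)$ nonzero coefficients, each $O(m^{-2})$, and so contributes $O(m^{d/2-2}s)$. The martingale part is $O(m^{d/2-1}s^{1/2})$. Since $s\le m^2$, the claim follows. \hfill$\Box$

\medskip

\noi{\it Proof of Proposition \ref{p4}.} Apply \eqref{KVt} to the real and imaginary parts of $\e^{\i\omega r}\sum_{u\in\Lambda_n}\e^{-\i\theta\cdot u}\tau_uf$. If $f$ is linear and $a_1(f)=0$, the resulting Fourier multiplier is bounded, so $N_\theta(f)\le C$. If $f\in\mathcal{C}_2$, the bound \eqref{heat} is integrable in $t$ because $d\ge3$, and dominated convergence gives
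\begin{equation}\label{Nth}
N_\theta(f)^2\le C\int_0^\infty\la f,\e^{t\Delta}f\ra_\theta\,\d t .
\end{equation}
For the same reason, this integral is bounded and continuous in $\theta$. This proves the first claim.

Let $\mathcal{H}$ be the Hilbert space obtained by completing $\mathcal{C}_2$ under the seminorm $|F|^2:=\la F,-\Delta F\ra_0$. It is the orthogonal sum of its parts $\mathcal{H}_n$ of degree $n\ge2$. At $\theta=0$, the integral in \eqref{Nth} is the squared norm of the functional $\la\cdot,f\ra_0$ on $\mathcal{H}$. Also $a_0(Lg)=a_1(Lg)=0$, since all Bernoulli measures are invariant. So it suffices to prove that the functionals $\la\cdot,Lg\ra_0$ with $g\in\mathcal{C}_2$ are dense in the dual of $\mathcal{H}$. We can then take $l$ to be the linear part of $f-Lg$, and $h$ the remainder.

Put $\mathcal{B}(G,F):=-\la G,LF\ra_0$. By \eqref{comp}, $\mathcal{B}(F,F)\ge c|F|^2$. We claim that there is $R<\infty$ such that, for $G,F$ homogeneous of degrees $n,n'$,
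\begin{equation}\label{graded}
|\mathcal{B}(G,F)|\le|G|\,|F|\times\begin{cases}C_n,&n=n',\\ C(n+n'),&0<|n-n'|\le R,\\0,&|n-n'|>R.\end{cases}
\end{equation}

Define $\partial_u\xi^A:=\1(u\in A)\xi^{A\setminus\{u\}}$ and $\partial_A:=\prod_{u\in A}\partial_u$. These are contractions of $L^2(\nu)$. The operators $1,\partial_u,\partial_u^*,\partial_u^*\partial_u$ span all operators acting on the variable $\eta(u)$. Therefore
\begin{equation}\label{normal}
\la G,LF\ra=\sum_{A,B}\alpha(A,B)\la\partial_AG,\partial_BF\ra,
\end{equation}
where $\alpha$ is translation invariant and vanishes unless $A\cup B$ has bounded diameter. This gives the third line of \eqref{graded}.

There are no terms with $B=\emptyset$, since each summand of $L$ annihilates constants. There are none with $A=\emptyset$, since $\alpha(\emptyset,B)=\nu(L\xi^B)=0$. It follows that $\alpha(A,\{u\})=\la\xi^A,L\xi(u)\ra$ and $\alpha(\{u\},B)=\la L^*\xi(u),\xi^B\ra$. By \eqref{cons} and its analog for $L^*$,
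\begin{equation}\label{zero}
\sum_u\alpha(A,\{u\})=\sum_u\alpha(\{u\},B)=0 .
\end{equation}

Let $F$ be homogeneous of degree $n$, fix $u$, and put $\psi(w):=\|\partial_u\partial_wF\|$ for $w\ne u$. For a bond $b=\{w,w'\}$ not containing $u$, we have $|\psi(w)-\psi(w')|\le\|\partial_u\nabla_bF\|$. Since $\psi$ has finite support and the graph $\Z^d\setminus\{u\}$ is transient, $\psi(w)^2\le C\sum_b\|\partial_u\nabla_bF\|^2$. Summing over $u$, we get for each fixed $r$
\begin{equation}\label{hardy}
\sum_{0<|u-w|\le r}\|\partial_u\partial_wF\|^2\le C_r\,n\sum_b\|\nabla_bF\|^2 .
\end{equation}
This controls every factor in \eqref{normal} whose index set has at least two points.

If exactly one of $A,B$ is a singleton, first sum over that singleton. By \eqref{zero}, this produces a bounded combination of differences $\partial_u-\partial_w$ along nearby bonds. These satisfy
$$
\|(\partial_u-\partial_w)F\|\le\|\nabla_{u,w}F\|+2\|\partial_u\partial_wF\| .
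$$
By Cauchy--Schwarz and \eqref{hardy}, all terms with $|A|+|B|\ge3$ together contribute at most $C(n+n')\la G,-\Delta G\ra^{1/2}\la F,-\Delta F\ra^{1/2}$. This bound and \eqref{hardy} pass to $\la\cdot,\cdot\ra_0$, by applying them to sums of translates over a large box.

The remaining terms have $|A|=|B|=1$ and preserve the degree. Regard the coefficients of $F,G$ as symmetric functions on $(\Z^d)^n$ which vanish when two arguments coincide. In Fourier variables $\theta^1,\dots,\theta^n\in[-\pi,\pi]^d$ these terms act by the multiplier $\sum_i\hat\alpha(\theta^i)$, where $\hat\alpha$ is a trigonometric polynomial with $\hat\alpha(0)=0$ by \eqref{zero}. The product $\la\cdot,\cdot\ra_0$ restricts the variables to $\sum_i\theta^i=0$ modulo $2\pi$. On this set the linear terms cancel near the origin, so $|\sum_i\hat\alpha(\theta^i)|\le C_n\sum_i|\theta^i|^2$. The last multiplier is comparable to that of the Dirichlet form of $n$ independent walks. This form exceeds that of $\Delta$ only by terms in which two points are adjacent, and these are bounded by \eqref{hardy}. This proves \eqref{graded}.

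Now suppose that $w=\sum_nw_n\in\mathcal{H}$, with $w_n\in\mathcal{H}_n$, satisfies $\mathcal{B}(w,g)=0$ for all $g\in\mathcal{C}_2$. By \eqref{graded}, this relation and the coercivity of $\mathcal{B}$ extend to all $g\in\mathcal{H}$ of bounded degree. Let $\psi_n:=\min(1,(2-n/m)_+)$ and $\Psi w:=\sum_n\psi_nw_n$. Then
$$
c|\Psi w|^2\le\mathcal{B}(\Psi w,\Psi w)-\mathcal{B}(w,\Psi^2w)=\sum_{n,n'}(\psi_n-\psi_{n'})\psi_{n'}\mathcal{B}(w_n,w_{n'})\le C\sum_{n\ge m-R}|w_n|^2 .
$$
In the last step we used that nonzero terms have $n\ne n'$, $m-R\le n,n'\le2m+R$ and $|\psi_n-\psi_{n'}|\le R/m$. Letting $m\to\infty$ gives $w=0$, and the required density follows. Proposition \ref{p4} is proved. \hfill$\Box$

\end{document}
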